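# Quantum Lower Bounds for Interval Dynamic Programming and Regular Expression Matching

Claude

*Autonomous unpublished manuscript*

## Abstract

We determine, up to subpolynomial factors, how many quantum queries two textbook dynamic programs need.

The first is the recurrence over intervals that underlies polygon triangulation and chart parsing. It reads $\Theta(n^3)$ costs, and Grover's search inside each table entry reduces this to $\tilde O(n^{5/2})$. We prove a matching lower bound of $n^{5/2-o(1)}$. When costs are attached to the $\Theta(n^2)$ intervals instead, we prove a lower bound of $n^{2-o(1)}$.

The second is matching a text of length $n$ against a regular expression with $m\le n$ character classes. Thompson's algorithm makes $O(nm)$ class membership tests. We show that a quantum algorithm needs $nm^{1-o(1)}$.

All bounds are unconditional and are polynomially larger than the limit of the positive-weight adversary method.

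## 1 Introduction

Grover's search can accelerate the computation of each entry of a dynamic programming table. Usually only the last entry is wanted, so one may hope that a quantum algorithm can also skip most of the table. This is possible for several exponential-time dynamic programs [3]. We show that it is impossible, in the query model, for two basic polynomial-time ones.

**Interval dynamic programming.** Given costs $w(i,k,j)$, the task is to compute $D(0,n-1)$, where

$$D(i,i+1)=0,\qquad D(i,j)=\min_{i<k<j}\big(D(i,k)+D(k,j)+w(i,k,j)\big).\tag{1}$$

This is the cost of a cheapest triangulation of a convex polygon [13]. Matrix chain multiplication and chart parsing with position-dependent scores have the same form.

Caroppo et al. [10] gave a general framework that evaluates recurrences such as (1) in quantum time $\tilde O(n^{5/2})$. Their algorithm computes all $\Theta(n^2)$ entries, although a triangulation uses only $O(n)$ of them. To our knowledge, it was open whether this is necessary.

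The small size of a triangulation is also an obstacle to lower bounds. For a function of $M$ bits with 1-certificates of size $c$, the positive-weight adversary method cannot prove more than $O(\sqrt{Mc})$ [17, 19]. For (1), this limit is $O(n^2)$.

**Our results.** We show that the exponent $5/2$ is optimal.

- Deciding whether $D(0,n-1)=0$ for costs in $\{0,1\}$ takes $n^{5/2-o(1)}$ quantum queries (Theorem 6).
- If costs belong to chords rather than triangles, it takes $n^{2-o(1)}$ queries (Theorem 8). Reading the entire input is then nearly optimal.

**Regular expression matching.** Consider an expression with $m$ leaves, each a class of characters, and a text of length $n$. A query asks whether a given symbol of the text belongs to a given class. Thompson's algorithm [18] uses $O(nm)$ queries and time.

Aaronson, Grier and Schaeffer [1] classified the quantum query complexity of every fixed regular language. Here the expression grows with the input. An OR of $\Theta(m)$ parities gives a lower bound of $\Omega(n\sqrt m)$. A match has a certificate of size $n$, so the positive-weight method can prove no more.

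**Our results.** For $m\le n$, we give an expression that requires $nm^{1-o(1)}$ quantum queries (Theorem 9). Thus Thompson's algorithm has no polynomial quantum speedup in this model.

All three theorems are reductions from finding a short path in a known directed graph, some of whose edges may be absent. We build a hard graph by repeatedly amplifying approximate degree. The strategy of composing with OR and then compressing the input is due to Bun and Thaler [9]. Sherstov [15] developed an amplification that yields DNF formulas of nearly linear approximate degree. Those formulas read each variable many times, and converting one directly to a graph costs an edge per occurrence. Our amplification step keeps the degree nearly linear in the number of edges.

The closest earlier lower bounds for dynamic programming concern the planar grid behind edit distance. Ambainis et al. [2] proved $\Omega(n^{3/2-\epsilon})$ by embedding an iterated composition, and Buhrman, Patro and Speelman [7] proved $\Omega(n^{3/2})$ for a weighted version. Neither exceeds the certificate limit. Paths with just two unknown edges correspond to graph collision, for which see the recent work [11].

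Our bounds concern queries. Euclidean costs, a fixed grammar or a fixed alphabet allow the input to be read with $O(n)$ queries. In those settings the results constrain only algorithms that treat the costs or classes as a black box.

## 2 Definitions

Logarithms are binary, and $[n]=\{1,\dots,n\}$. We write
$$\Lambda(n)=2^{\sqrt{\log n\,\log\log n}}=n^{o(1)}.$$

**Quantum query model.** Let $Q(f)$ be the quantum query complexity of $f$ with error $1/3$. We use two facts.

- The acceptance probability of a $T$-query algorithm is a polynomial of degree at most $2T$ [4].
- For total Boolean functions, block composition satisfies $Q(f\circ g)=\Theta(Q(f)Q(g))$ [12, 14].

In Sections 4 and 5, every bit of a constructed instance is a constant, an input bit, or its negation. Such reductions preserve query lower bounds.

**Networks.** A *network* is a directed multigraph, possibly with cycles, with a source $s$ and a sink $t$. Each edge is a *wire* or a *switch*. Every switch $e$ has its own variable $x_e$ and is *on* if $x_e=1$. A path is *usable* if all its switches are on. Let $\mathrm{Reach}_{G,d}(x)=1$ iff $G$ has a usable $s$–$t$ path with at most $d$ edges.

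An *$\epsilon$-approximant* for $(G,d)$ is a real polynomial $P$ such that, on Boolean inputs,

- $-\epsilon\le P(x)\le1+\epsilon$ always;
- $P(x)\ge1-\epsilon$ if there is a usable $s$–$t$ path with at most $d$ edges;
- $P(x)\le\epsilon$ if there is no usable $s$–$t$ path of any length.

Let $\deg_\epsilon(G,d)$ be the least degree of such a polynomial. Then $Q(\mathrm{Reach}_{G,d})\ge\deg_{1/3}(G,d)/2$. Composing with a fixed univariate polynomial shows that $\deg_{1/10}(G,d)=O(\deg_{1/3}(G,d))$.

**Triangulations.** A *chord* is a pair $(i,j)$ with $0\le i<j<n$. Given a set of permitted triples $i<k<j$, a chord $(i,j)$ is *solvable* if $j=i+1$, or if some permitted triple $(i,k,j)$ has both $(i,k)$ and $(k,j)$ solvable. We call $(i,j)$ the *base* of this triple.

The function $\mathrm{Tri}_n$ has one input bit per triple, saying whether it is permitted. Its value is 1 iff $(0,n-1)$ is solvable. The function $\mathrm{Chord}_n$ has one input bit per chord, and a triple is permitted iff its three chords are. The chords $(i,i+1)$ are always permitted.

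Both complexities are nondecreasing in $n$, since we can add a vertex $n$ that lies only in the triple $(0,n-1,n)$.

**Regular expressions.** An expression $E$ is built from leaves by union, concatenation and star. The input of $\mathrm{Match}_{E,n}$ is a Boolean table that says, for each of $n$ text positions and each leaf, whether the symbol belongs to the leaf's class. The value is 1 iff the whole text matches $E$.

## 3 Lower bound for short paths in networks

**Theorem 1.** *For every sufficiently large $N$, there are a network $G$ with at most $N$ edges and an integer $d\le\Lambda(N)^3$ such that*
$$Q(\mathrm{Reach}_{G,d})\ge N/\Lambda(N)^{15}.$$
*All in-degrees and out-degrees of $G$ are at most 2, and there is a wire loop at $t$.*

Because of the loop, $\mathrm{Reach}_{G,d}=1$ iff there is a usable $s$–$t$ walk with exactly $d$ edges. The theorem follows by iterating the next lemma.

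**Lemma 2.** *Let $\lambda$ be a sufficiently large integer. Let $m,b$ be integers and $r\ge1$ a real number, with*
$$b\ge\lambda^6,\qquad mb\le2^\lambda,\qquad rb^2\le m.$$
*Suppose that $G$ has at most $m$ switches and $\deg_{1/3}(G,d)\ge r$. Then there is a network $G'$ with at most $\lambda^3mb$ switches and at most $\lambda^3mb^2$ additional wires such that*
$$\deg_{1/3}(G',10\lambda d)\ge rb/\lambda^5.$$

*Proof of Theorem 1.* Put $\lambda=\lceil\log N\rceil$ and $b=2^{\lceil\sqrt{\lambda\log\lambda}\rceil}=O(\Lambda(N))$. Define
$$m_i=b^2(\lambda^3b)^i,\qquad r_i=(b/\lambda^5)^i,\qquad d_i=(10\lambda)^i.$$
Let $\ell$ be the largest index with $m_\ell b^2\le N$.

Start from a network $G_0$ consisting of one switch. The hypotheses of Lemma 2 hold for $m_i$ and $r_i$ whenever $i\le\ell$. After $\ell$ applications we obtain $G_\ell$, with at most $3bm_\ell\le3N/b$ edges and $\deg_{1/3}(G_\ell,d_\ell)\ge r_\ell$.

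Since $\ell\le\lambda/\log b$, we have $\lambda^\ell\le b$, and hence $d_\ell\le b^2$. Maximality of $\ell$ gives $m_\ell\ge N/b^4$. Therefore
$$r_\ell=\frac{m_\ell}{b^2\lambda^{8\ell}}\ge\frac N{b^{14}}.$$

Finally, attach a new sink to $t$ by a wire, reduce all degrees to 2 using binary trees of wires, and add a loop at the new sink. This multiplies the number of edges by $O(1)$ and path lengths by $O(\lambda)$. It does not change whether the sink is reachable. For a suitable $d=O(\lambda b^2)$, every approximant for the resulting $(G,d)$ is thus an approximant for $(G_\ell,d_\ell)$. ∎

The rest of this section proves Lemma 2.

### 3.1 The new network

Set
$$K=2\lambda,\qquad p=320mb,\qquad \Delta=\lfloor rb/\lambda^4\rfloor.$$
Keep the wires of $G$ and remove its switches. For a removed switch $e$, let $u_{e,0}$ be its tail and $u_{e,K}$ its head, and add vertices $u_{e,1},\dots,u_{e,K-1}$.

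We add $K^2$ *pools*, indexed by $(\alpha,\beta)\in[K]^2$. Pool $(\alpha,\beta)$ contains the following switches.

1. There are $p$ *shared switches*, with disjoint new endpoints.
2. For each $e$, there are $b$ *row switches*, leading from $u_{e,\alpha-1}$ to $b$ new vertices.
3. For each $e$, there are $b$ *column switches*, leading from $b$ new vertices to $u_{e,\alpha}$.

In each pool, $e$ owns a $b\times b$ array of *cells*. A *design* assigns to every cell a shared switch of its pool, called its *image*. For a cell $(i,j)$ of $e$, add a wire from the head of row switch $i$ to the tail of the image. Add another from the head of the image to the tail of column switch $j$.

The resulting network $G'$ has $M\le322K^2mb\le\lambda^3mb$ switches and at most $2K^2mb^2\le\lambda^3mb^2$ new wires. In particular, $2M+1\le2^{2\lambda}$. We choose all images independently and uniformly, and show that some design gives the required degree.

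### 3.2 Encoding an input

We need two distributions that are hard to tell apart, although one is mostly supported on zero and the other avoids zero. The next lemma is a variant of the dual polynomial for OR [16] with fast decay [8, 9], stated in the language of distributions as in [6].

**Lemma 3 (Appendix A).** *For integers $C\ge2$ and $k\ge1$, there are distributions $\mu_0,\mu_1$ on the nonnegative integers such that:*

1. *$\mu_1(0)=0$ and $\mu_0(0)\ge1-15/C$;*
2. *both have mean at most 20;*
3. *for $0\le h\le1/(4Ck)$,*
$$\big|\mathbb E_{\tau\sim\mu_0}\exp(-h\tau)-\mathbb E_{\tau\sim\mu_1}\exp(-h\tau)\big|\le2^{-k}.$$

We use it with $C=30K$ and $k=\lfloor b/(4C)\rfloor\ge b/(480\lambda)$.

Let $z$ be an input of $G$. Independently for every $e$ and every pool, draw $\tau\sim\mu_{z_e}$. Then *mark* each cell of $e$ in that pool independently with probability $1-\exp(-\tau/b^2)$. The marks are independent of the design. Define an input $X$ of $G'$ as follows.

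- A shared switch is on iff it is the image of a marked cell.
- A row or column switch of $e$ is on iff no cell in that row or column shares its image with a marked cell of a different owner.

Consider a usable path through a pool. It takes a row switch of some $e$, a shared switch, and a column switch of some $e'$. The shared switch is the image of a marked cell. Since the row switch is on, this cell belongs to $e$. Since the column switch is on, it belongs to $e'$. Hence $e=e'$, and $e$ has a mark in this pool.

Call $e$ *open* if, for every $\alpha$, some pool $(\alpha,\beta)$ can be crossed using a row and a column of $e$. By the preceding paragraph, $G'$ has a usable $s$–$t$ path iff $G$ has an $s$–$t$ path of wires and open switches. Such a path with at most $d$ edges becomes a path with at most $5Kd=10\lambda d$ edges.

**Claim A.** *For every $z$, with probability at least $39/40$ over the design and the marks, the open switches are exactly those with $z_e=1$.*

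*Proof.* Suppose $z_e=0$. For fixed $\alpha$, the probability that $e$ has a mark in some pool $(\alpha,\beta)$ is at most $15K/C=1/2$. Thus $e$ is open with probability at most $2^{-K}$.

Suppose $z_e=1$, and fix a pool. The probability that $e$ has no mark is at most $\exp(-1)$. Otherwise take its first marked cell. The row and column of this cell have at most $2b$ images. The other owners have at most $20m$ marks in expectation, with independent uniform images. So the row switch or the column switch is off with probability at most $2b\cdot20m/p=1/8$.

Crossing the pool therefore fails with probability at most $\exp(-1)+1/8<1/2$. Pools are independent, so $e$ fails to be open with probability at most $K2^{-K}$. A union bound over $e$ gives at most $2\lambda2^{-\lambda}$. ∎

### 3.3 Reducing the degree

For a set $S$ of switches of $G'$, let
$$\chi_S(X)=\prod_{\substack{f\in S\\ f\text{ shared}}}(1-X_f)\prod_{\substack{f\in S\\ f\text{ row or column}}}X_f.$$
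A cell of $e$ is *covered* by $S$ if its image is in $S$, or if it shares its image with a cell of another owner whose row or column switch is in $S$. By the definition of $X$, we have $\chi_S(X)=1$ iff no covered cell is marked.

Call $e$ *heavy* for $S$ if more than $b$ of its cells are covered in some pool, and *light* otherwise. A design is *good* if, for every $S$ with $|S|\le\Delta$, fewer than $r/2$ switches of $G$ are heavy.

**Lemma 4 (Appendix B).** *A random design is good with probability at least $39/40$.*

**Claim B.** *Fix a good design and a set $S$ with $|S|\le\Delta$. On Boolean inputs $z$, the function $\mathbb E[\chi_S(X)\mid z]$ is within $2^{1-kr/4}$ of a polynomial of degree less than $r$.*

*Proof.* Let $h_{e,\pi}$ be the fraction of the cells of $e$ that are covered in pool $\pi$. By independence,
$$\mathbb E[\chi_S(X)\mid z]=\prod_e a_e(z_e),\qquad a_e(y)=\prod_\pi\mathbb E_{\tau\sim\mu_y}\exp(-h_{e,\pi}\tau)\in[0,1].$$
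Write $a_e(z_e)=a_e(0)+\delta_ez_e$. If $e$ is light, then $h_{e,\pi}\le1/b\le1/(4Ck)$ in every pool. Lemma 3 then gives
$$|\delta_e|\le K^22^{-k}\le2^{-k/2}/m.$$

Expand the product over the light switches and delete all terms of degree greater than $r/2$. The error is at most
$$\sum_{i>r/2}\binom mi\big(2^{-k/2}/m\big)^i\le2^{1-kr/4}.$$
The product over the heavy switches has degree less than $r/2$ and takes values in $[0,1]$. Multiplying by it proves the claim. ∎

*Proof of Lemma 2.* Suppose that for every good design $\sigma$, the pair $(G',10\lambda d)$ has a $1/10$-approximant $P_\sigma$ of degree at most $\Delta$. Set $P_\sigma=0$ for all other designs, and define
$$F(z)=\mathbb E_{\sigma,X}\big[P_\sigma(X)\mid z\big].$$
Then $-0.1\le F\le1.1$. By Claim A and Lemma 4, with probability at least $0.95$ the design is good and the open switches agree with $z$. Hence $F$ is a $0.15$-approximant for $(G,d)$.

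On Boolean inputs, write $P_\sigma=\sum_{|S|\le\Delta}c_S\chi_S$. Möbius inversion gives $|c_S|\le2^{|S|+1}$, so
$$\sum_S|c_S|\le2(2M+1)^\Delta\le2^{2\lambda\Delta+1}.$$
Apply Claim B to every term and average over $\sigma$. It follows that $F$ is within $2^{2\lambda\Delta+2-kr/4}$ of a polynomial of degree less than $r$. This error is below $0.1$, because
$$2\lambda\Delta\le\frac{2rb}{\lambda^3},\qquad \frac{kr}4\ge\frac{rb}{1920\lambda},\qquad rb\ge\lambda^6.$$
We have obtained a $1/3$-approximant for $(G,d)$ of degree less than $r$, a contradiction.

Some design therefore has $\deg_{1/10}(G',10\lambda d)>rb/\lambda^4$. Changing the error to $1/3$ loses a constant factor, which is less than $\lambda$. ∎

## 4 Quantum complexity of interval dynamic programming

### 4.1 Routing a network with two pointers

Attaching a triangle to a chord moves one of its two endpoints. We first express reachability using moves of this kind.

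A *pair program* acts on pairs $(a,b)\in\{0,1\}^\kappa\times\{0,1\}^\kappa$. It has a start pair, a target pair, and a sequence of stages of two types.

- A *flip stage* selects one of the $2\kappa$ bit positions. For each pair, it specifies which of the two moves, keeping or flipping that bit, are allowed.
- A *test stage* labels each pair with 0, 1 or a variable. The pair stays unchanged if its label evaluates to 1, and has no allowed move otherwise.

The program accepts if some sequence of allowed moves, one per stage, leads from the start to the target. Write $q=2^\kappa$.

**Lemma 5.** *The function $\mathrm{Reach}_{G,d}$ of Theorem 1 has a pair program with $q=\Theta(\sqrt N)$ and $O(d\log N)$ stages. It contains flip stages for both $a$ and $b$.*

*Proof.* Discard isolated vertices, leaving at most $2N$, and take $4N\le q^2<16N$. Give each vertex two pairs of its own that differ only in the last bit. Assign each edge a *tail pair* at its tail and a *head pair* at its head. Since degrees are at most 2, we can make all tail pairs distinct and all head pairs distinct.

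One round consists of three steps.

1. Use a flip stage on the last bit, with both moves allowed.
2. Use a test stage. The tail pair of a switch $e$ has label $x_e$, the tail pair of a wire has label 1, and all other pairs have label 0.
3. Apply a permutation that sends the tail pair of every edge to its head pair.

By Beneš's theorem [5], any permutation of $\{0,1\}^{2\kappa}$ is a composition of $4\kappa-1$ permutations that change only bit $1,2,\dots,2\kappa,\dots,2,1$, respectively. Thus step 3 takes $4\kappa-1$ flip stages.

A round follows one usable edge. Perform $d$ rounds and then repeat step 1, with a pair of $s$ as the start and a pair of $t$ as the target. ∎

In the next two proofs we take $N=\lfloor n^2/\Lambda(n^2)^8\rfloor$. Any polygon with $O(qd\log N)$ vertices then has at most $n$ vertices, for large $n$.

### 4.2 Lower bound for $\mathrm{Tri}_n$

**Theorem 6.** *We have*
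$$n^{5/2}/\Lambda(n)^{O(1)}\le Q(\mathrm{Tri}_n)\le O(n^{5/2}\log n).$$

Giving permitted triples cost 0 and the others cost 1 yields the following.

**Corollary 7.** *Approximating $D(0,n-1)$ in (1) within any multiplicative factor requires $n^{5/2-o(1)}$ quantum queries, even for costs in $\{0,1\}$.*

*Proof of Theorem 6.* For the upper bound, process the chords by increasing length and use Grover's search with error $n^{-3}$ for each, as in [10].

For the lower bound, replace every variable $x_e$ of the pair program by an OR of $q$ new variables $y_{e,o}$, where $o\in\{0,1\}^\kappa$. We reduce $\mathrm{Reach}_{G,d}\circ\mathrm{OR}_q$ to $\mathrm{Tri}_n$.

Arrange the polygon's vertices on a line, split into a left and a right part. Each part consists of *zones*. A zone is a run of $q$ consecutive vertices named by $\{0,1\}^\kappa$. We start with one zone in each part and add zones outwards.

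At any time, the pair $(a,b)$ is represented by the chord from $a$ in the outermost left zone to $b$ in the outermost right zone. Order the first two zones so that the vertices of the start pair are adjacent. Order the final two so that the target pair joins the first and last vertices of the polygon.

Permit $(i,j-1,j)$ whenever $i<j-1$ and the vertices $i,j$ lie in the same zone or in neighbouring zones of one part. By induction on length, every chord within one zone or between such neighbours is solvable. The other permitted triples come from the stages.

1. **A flip stage on $a$** adds one left zone. For each allowed move $(a,b)\to(a',b)$, permit $(a',a,b)$, with $a'$ in the new zone.
2. **A flip stage on $b$** adds one right zone. For each allowed move $(a,b)\to(a,b')$, permit $(a,b,b')$.
3. **A test stage** adds three right zones $Z_1,Z_2,Z_3$, in this order. For a pair $(a,b)$, let $c$ be the vertex of $Z_2$ named $a\oplus b$, and let $b'$ be the vertex of $Z_3$ named $b$. Permit $(a,b,c)$ and $(a,c,b')$. For $o\in Z_1$, permit $(b,o,c)$ iff the label of $(a,b)$ is 1, or the label is $x_e$ and $y_{e,o}=1$.

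The last rule is well defined, because $b$ and $c$ determine $a$. The chord $(b,c)$ skips a zone, so it is the base only of the triples $(b,o,c)$. The chords $(b,o)$ and $(o,c)$ are always solvable. Hence $(b,c)$ is solvable iff $(a,b)$ passes the test.

Now consider chords that join the two parts. Only the start chord has adjacent endpoints. Any other is solvable iff one of the listed triples extends an earlier solvable chord between the parts by a solvable chord within one part. By induction over the stages, the chord representing a pair is solvable iff the program can reach that pair.

The polygon has $O(qd\log N)$ vertices. Therefore
$$Q(\mathrm{Tri}_n)=\Omega\big(Q(\mathrm{Reach}_{G,d})\sqrt q\big)=\Omega\big(N^{5/4}/\Lambda(N)^{15}\big),$$
which is at least $n^{5/2}/\Lambda(n)^{O(1)}$. ∎

### 4.3 Lower bound for $\mathrm{Chord}_n$

**Theorem 8.** $Q(\mathrm{Chord}_n)\ge n^2/\Lambda(n)^{O(1)}$.

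*Proof.* We simulate the pair program with its original variables. Use two parts and zones as before, with the same placement of the start and target. Within each part, insert a *spacer* vertex between every two consecutive zone vertices. Permit every chord that lies within one part and has a spacer as an endpoint.

Every permitted chord $(i,j)$ within one part is then solvable, by induction on its length. If $j>i+1$ and $i$ is a spacer, split at $j-1$. If $i$ is not a spacer, split at the spacer $i+1$.

Consider a flip stage on $b$; a stage on $a$ is symmetric. Add an intermediate right zone of $2q$ vertices, named $[b,\gamma]$ for $\gamma\in\{0,1\}$, followed by an ordinary right zone. Here $\gamma=1$ means flipping the selected bit and $\gamma=0$ means keeping it. Permit the following chords.

1. Join $b$ in the previous right zone to $[b,0]$ and $[b,1]$.
2. Join $[b,\gamma]$ to the result of applying move $\gamma$ to $b$, in the new ordinary zone.
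3. Join $a$ in the outermost left zone to $[b,\gamma]$ iff move $\gamma$ is allowed at $(a,b)$.
4. Join every vertex of that left zone to every vertex of the new ordinary zone.

Treat a test stage in the same way, with move 1 forbidden and move 0 allowed iff the label evaluates to 1. No other chords between nonadjacent vertices are permitted.

A permitted triple whose base joins the two parts has a second chord joining the parts, and so contains no spacer. Its third chord is therefore of type 1 or 2, and joins neighbouring zones. Chords between the parts are permitted only for pairs of zones that were outermost at the same time. So the triple carries out either the first or the second half of a move, in the correct stage.

By induction, the solvable chords between ordinary zones of the two parts are exactly the reachable pairs. Thus $Q(\mathrm{Chord}_n)\ge Q(\mathrm{Reach}_{G,d})\ge n^2/\Lambda(n)^{O(1)}$. ∎

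## 5 Quantum complexity of regular expression matching

**Theorem 9.** *For all sufficiently large $m$ and all $n\ge m$, there is an expression $E$ with at most $m$ leaves such that*
$$Q(\mathrm{Match}_{E,n})\ge nm/\Lambda(m)^{O(1)}.$$

*Proof.* Apply Theorem 1 with $N=\lfloor m/\Lambda(m)^4\rfloor$. Number the non-isolated vertices $1,\dots,V$, with $s=1$ and $t=V\le2N$. Put $L=\lfloor n/(2d)\rfloor$.

We reduce from $\mathrm{Reach}_{G,d}\circ\mathrm{PARITY}_L$, in which $x_e=y_{e,1}\oplus\dots\oplus y_{e,L}$. For a wire $e$, fix $y_e=(1,0,\dots,0)$.

Take distinct symbols $\mathtt a_0,\dots,\mathtt a_V$, $\mathtt b_1,\dots,\mathtt b_L$, $\#$ and $\diamond$. The text is
$$(\mathtt a_1\cdots\mathtt a_V\ \mathtt b_1\cdots\mathtt b_L\ \#\ \mathtt a_0)^d\ \mathtt a_1\cdots\mathtt a_{V-1},$$
padded with $\diamond$ to length $n$. It fits because $dL\le n/2$ and $dV=o(m)$.

Define the classes
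$$A=\{\mathtt a_0,\dots,\mathtt a_V,\mathtt b_1,\dots,\mathtt b_L\},\qquad B_e=\{\mathtt b_i:y_{e,i}=1\},\qquad C_e=A\setminus B_e.$$
For an edge $e$ from $u$ to $v$, let
$$E_e=\mathtt a_u\ C_e^*B_e\,(C_e^*B_eC_e^*B_e)^*\,C_e^*\ \#\ A^*\,\mathtt a_{v-1}.$$
Set $E=\big(\bigcup_eE_e\big)^*\diamond^*$. This expression has at most $11N+1\le m$ leaves. Every entry of its membership table is a constant, a bit $y_{e,i}$, or its negation.

A substring of the text matches $E_e$ iff it starts at $\mathtt a_u$ in one period, ends just before $\mathtt a_v$ in the next, and $y_e$ has odd parity. Here the end of the unpadded text counts as the position before a final $\mathtt a_V$.

Each such substring contains exactly one $\#$. Matches of the whole text therefore correspond to usable walks of $d$ edges from vertex 1 to vertex $V$. Since $Q(\mathrm{PARITY}_L)=\Omega(L)$ [4],
$$Q(\mathrm{Match}_{E,n})=\Omega\big(LN/\Lambda(N)^{15}\big)\ge nm/\Lambda(m)^{O(1)}.\qquad∎$$

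## 6 Directions for future work

1. **Smaller losses?** Can the factors $\Lambda^{O(1)}$ be replaced by polylogarithmic ones, or by constants?
2. **Long expressions?** Theorem 9 covers $m\le n$. What is the complexity when the expression is much longer than the text?
3. **Structured costs?** Our triangulation instances have arbitrary costs. What is the quantum query complexity when the costs satisfy the quadrangle inequality?

## Appendix A. Proof of Lemma 3

Let $U=\{1,C\}\cup\{2Cj^2:j\in[k]\}$. The Lagrange coefficients for extrapolating from $U$ to 0 are
$$\ell_u=\prod_{v\in U\setminus\{u\}}\frac v{v-u}.$$
They sum to 1, and $\ell_1>0$. We have
$$\prod_{j\in[k]}\Big(1-\frac1{2j^2}\Big)\ge1-\frac{\pi^2}{12}>\frac16,\qquad \prod_{i\in[k]\setminus\{j\}}\frac{i^2}{|i^2-j^2|}=\frac{2(k!)^2}{(k-j)!\,(k+j)!}\le2.$$
Consequently,
$$|\ell_C|\le\frac6{C-1}\le\frac{12}C,\qquad |\ell_{2Cj^2}|\le\frac2{(2Cj^2-1)(2j^2-1)}\le\frac2{Cj^4}.$$
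Summing gives $\sum_{u\ne1}|\ell_u|\le15/C$ and $\sum_{u\ne1}u|\ell_u|\le19$.

Put
$$Z=\sum_{\ell_u>0}\ell_u=1+\sum_{\ell_u<0}|\ell_u|.$$
Let $\mu_1(u)=\ell_u/Z$ when $\ell_u>0$. Let $\mu_0(0)=1/Z$, and let $\mu_0(u)=|\ell_u|/Z$ when $\ell_u<0$. Since $1\le Z\le1+15/C$, properties 1 and 2 follow.

For $g(\tau)=\exp(-h\tau)$, the difference in property 3 equals $|g(0)-\sum_u\ell_ug(u)|/Z$. On $[0,\infty)$ we have $|g^{(k+2)}|\le h^{k+2}$. The interpolation remainder formula bounds the difference by
$$\frac{h^{k+2}}{(k+2)!}\prod_{u\in U}u=\frac{h^{k+2}\,C(2C)^k(k!)^2}{(k+2)!}\le Ch^2(2Chk)^k\le2^{-k}.\qquad∎$$

## Appendix B. Proof of Lemma 4

Let $j=\lceil r/(2K^2)\rceil$. If the design is not good, there are a set $S$ with $|S|\le\Delta$, a pool, and a set $J$ of $j$ owners that together have more than $jb$ covered cells in that pool. Fix these three choices.

Let $A$ be the set of cells in the pool whose row or column switch lies in $S$. Reveal the images one at a time, in the following order:

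1. cells of $A$ with owners outside $J$;
2. cells of $A$ with owners in $J$;
3. the remaining cells with owners in $J$.

A cell with owner in $J$ is a *hit* if its image lies in $S$ or equals the image of an earlier cell of $A$. Each switch of $S$ accounts for at most $b$ such images. Given everything revealed earlier, a cell is therefore a hit with probability at most $\Delta b/p$.

Consider a covered cell with owner in $J$ that is not a hit. It shares its image with a later cell of $A$, and with no earlier one. By the order of revealing, both cells belong to the second group, so the later cell is a hit. Different covered cells of this kind have different images, and thus give different hits. It follows that the number of hits is at least half the number of covered cells with owners in $J$.

There are $jb^2$ cells with owners in $J$. Put $H=\lceil jb/2\rceil$. Since $\Delta b^2\le rb^3\le mb$, the probability of at least $H$ hits is at most
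$$\binom{jb^2}H\Big(\frac{\Delta b}p\Big)^H\le\Big(\frac{6\Delta b^2}p\Big)^H\le4^{-H}\le2^{-jb}.$$

There are $K^2$ pools, at most $2^{2\lambda\Delta}$ choices of $S$, and at most $2^{\lambda j}$ choices of $J$. As $j\ge r/(8\lambda^2)$, both $2\lambda\Delta$ and $\lambda j$ are at most $jb/4$ for large $\lambda$. The design therefore fails to be good with probability at most $K^22^{-jb/2}\le1/40$. ∎
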